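\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\title{Zero entropy in higher genus: approximation by integrable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a non-wandering, orientation preserving homeomorphism of a closed orientable surface with zero topological entropy is a uniform limit of smooth integrable diffeomorphisms. The genus and the isotopy class are arbitrary. This answers the $C^0$ form of a question of Katok on these surfaces. The main step is a closing lemma for transitive pieces with genus. It rests on a bounded deviation theorem for Dehn twist classes and on a higher genus version of Boyland's theorem on monotone orbits.
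\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{GT1,GT2}, Guih\'eneuf and Tal study homeomorphisms of hyperbolic surfaces isotopic to the identity. Outside the chaotic classes of \cite{GSGL}, they obtain bounded deviations with respect to closed geodesics and to oriented minimal laminations. Behind these results lies the expectation that a surface map without entropy is close to an integrable one. Katok asked whether this is literally true: \emph{in low dimensions, is every conservative system with zero topological entropy a limit of integrable systems?} (See \cite[Section~1.1]{Bra}.)

For the $C^0$ topology, Bramham \cite{Bra} gave a positive answer for smooth irrational pseudo-rotations of the disc. Le Calvez extended it to the $C^1$ case \cite{LC16}, and had earlier treated minimal $C^1$ diffeomorphisms of the torus homotopic to the identity \cite{LC04}. Bramham and Zhang \cite{BZ} obtained smooth approximations for pseudo-rotations of the annulus with generic rotation number. On the sphere, Franks and Handel \cite{FH} and Le Calvez and Tal \cite{LCT18,LCT22} decompose a conservative map with zero entropy into invariant annuli. Brandenbursky and Khanevsky \cite{BK} showed that autonomous Hamiltonian flows do not suffice as approximations.

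The case of flows shows what changes when the surface has genus. Besides annuli of closed orbits, an area preserving flow can have quasi-minimal pieces. One removes them by making the closed $1$-form that defines the flow rational. A homeomorphism has no such form, and its invariant sets may be wild. Closing one of its orbits carelessly produces a pseudo-Anosov braid, which no map with zero entropy can have. Most of this article explains how to close orbits in such pieces without producing these braids.

\subsection{Main results}

Surfaces are orientable and homeomorphisms preserve the orientation. A homeomorphism is \emph{non-wandering} if every nonempty open set meets one of its positive iterates. This holds as soon as it preserves the area.

\subsubsection*{Approximation by integrable maps}

We call a diffeomorphism \emph{integrable} if it is $C^\infty$, preserves a smooth area form, and preserves a Morse--Bott function whose critical set is a finite union of points and circles.

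\begin{theo}\label{ThMain}
Let $S$ be a closed connected surface and $f$ a non-wandering homeomorphism of $S$ with zero topological entropy. Then $f$ is a uniform limit of integrable diffeomorphisms.
\end{theo}

\begin{corollary}\label{CoroMain}
An area preserving $C^{1+\alpha}$ diffeomorphism of a closed surface, $\alpha>0$, has zero topological entropy if and only if it is a uniform limit of integrable diffeomorphisms.
\end{corollary}

\begin{rem}
As in \cite{Bra}, the invariant area form depends on the approximation. We do not know whether it can be prescribed. We say nothing about convergence in finer topologies.
\end{rem}

\subsubsection*{Bounded deviations for multitwists}

A \emph{multitwist} is a product of powers of Dehn twists along disjoint curves. Let $M$ be a closed hyperbolic surface. Let $F$ be a homeomorphism isotopic to a multitwist along distinct closed geodesics, with nonzero exponents. Denote by $\T$ the tree dual to the lifts of these geodesics, and by $v(z)$ the vertex whose region contains $z\in\wt M$ (either vertex if $z$ is on a geodesic). A lift $\wt F$ acts on $\T$ through the circle at infinity, and
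\begin{equation}\label{EqItin}
v_n(z)=\wt F^{-n}\cdot v\big(\wt F^n(z)\big)
\end{equation}
does not depend on the lift. The distance from $v_0(z)$ to $v_n(z)$ counts the essential crossings of the orbit with the twisting curves.

\begin{theo}\label{ThTwist}
If $F$ has zero topological entropy, then $d_\T(v_0(z),v_n(z))$ is bounded independently of $z$ and $n$.
\end{theo}

This is a counterpart, for these isotopy classes, of \cite[Theorem~A]{GT1}. For the torus, see \cite{ATG}.

\subsubsection*{Tame periodic orbits}

A finite invariant set $X$ is \emph{tame} if some power of the homeomorphism is isotopic, relative to $X$, to a possibly trivial multitwist. Equivalently, the Nielsen--Thurston decomposition relative to $X$ has no pseudo-Anosov component. The next result is an analogue of theorems of Boyland for the annulus \cite{Boy92} and of Parwani for the torus \cite{Par}.

\begin{theo}\label{ThTame}
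Let $W$ be a surface of finite type with $\chi(W)<0$ and $g$ a homeomorphism isotopic to the identity. Suppose that $g$ has non-contractible periodic orbits, and that no nonempty sum of their homology classes vanishes in $H_1(W,\R)$. Then one of these orbits is tame.
\end{theo}

\subsection{Proof strategy and plan of the paper}

We perturb $f$ so as to create a tame finite invariant set that is almost dense. Then we show that a homeomorphism with such a set is close to an integrable one.

The orbit of a small disc $B$ without periodic points has a connected component $V$ containing $B$. Either $V$ is planar after shrinking $B$, or it keeps its genus however we shrink $B$. The second case is the topological counterpart of the minimal non-closed classes of \cite{GT2}, with no assumption on the rotation speed. It is treated in Section~\ref{SecGenus}. Theorem~\ref{ThTwist}, proved in Section~\ref{SecTwist}, is used to show that no twisting takes place in such a piece. Forcing theory shows that orbits run through the piece in only one direction, as in \cite[Theorems~A and~E]{GT2}. A version of Theorem~\ref{ThTame}, proved in Section~\ref{SecTame} with the Thurston norm, then turns any closed orbit into a tame one.

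Planar pieces are treated in Section~\ref{SecPlanar}. Section~\ref{SecModel} builds the integrable map, and Section~\ref{SecEnd} assembles the proof.

\section{Notations and preliminaries}

\subsection{Invariant open sets}\label{SubOpen}

Let $f$ be non-wandering. Then its powers are non-wandering, recurrent points are dense, and every component of an invariant open set is periodic. By Brouwer's theorem, every invariant open disc contains a fixed point. As in \cite{KT}, for an open disc $D$ we consider $U(D)=\bigcup_{n\in\Z}f^n(D)$ and its component $V(D)$ containing $D$.

Let $X_0$ be a finite invariant set, which we take nonempty whenever $f$ has a periodic point. Let $V\subset S\setminus X_0$ be open and connected. The \emph{fill} $W$ of $V$ is the union of $V$ with the discs of $S\setminus X_0$ bounded by curves of $V$. It is $\pi_1$-injective in $S\setminus X_0$, hence of finite type. It has the genus of $V$, and $V$ accumulates on each of its ends. The components of $W\setminus V$ are compact; we call them \emph{holes}.

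If $V$ is periodic, its return map extends to the end compactification $\ol W$, which is a closed surface. If $f$ has zero entropy, so does this extension, by the variational principle.

To \emph{close} an orbit segment whose endpoints lie in $D$, we join the last point to the first by an arc of $D$ avoiding the other points. We then compose $f$ with a homeomorphism that pushes along this arc and is supported in a thin disc around it.

\subsection{Nielsen--Thurston theory}

A homeomorphism with zero entropy has only tame finite invariant sets \cite{Boy94}. We treat the ends of a surface as marked points. A periodic orbit of a pseudo-Anosov map is \emph{interior} if it avoids the boundary and the marked points.

\begin{theorem}[\cite{Hal,Boy94,Boy99}]\label{ThPersist}
Let $\Phi$ be the Nielsen--Thurston representative of $g$ relative to a finite invariant set. For every interior periodic orbit of a pseudo-Anosov component of $\Phi$, there is a periodic orbit of $g$ with the same period and the same braid type. The two orbits are isotopic in the mapping torus.
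\end{theorem}

\begin{theorem}[\cite{Thu,Fri}; see also \cite{Lan}]\label{ThFried}
Let $N^\circ$ be the mapping torus of a pseudo-Anosov map of a compact surface. The Thurston norm on $H^1(N^\circ,\R)$ is non-degenerate, and fibres minimise it. The cone spanned by the periodic orbits in $H_1(N^\circ,\R)$ is spanned by finitely many of them, and the norm is linear on the dual cone.
\end{theorem}

A periodic orbit in the annulus is \emph{monotone} if it has the braid type of an orbit of a rigid rotation. Such an orbit is tame. The endpoints of the \emph{Farey interval} of an irreducible fraction $p/q$, $q\ge2$, are the two nearest fractions with denominator smaller than $q$.

\begin{theorem}[\cite{Boy92}]\label{ThBoyland}
Consider a homeomorphism of the closed annulus isotopic to the identity. Every rational in its rotation set is the rotation number of a monotone orbit. A non-monotone orbit of period $q$ and irreducible rotation number $p/q$ is of pseudo-Anosov type, and the rotation set then contains the Farey interval of $p/q$.
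\end{theorem}

\subsection{Forcing theory}

Horseshoes are understood in the sense of \cite{LCT22}. A horseshoe for a lift of $f$ to a covering space gives positive entropy to $f$.

\begin{theorem}\label{ThAnnulus}
Let $H$ be a homeomorphism of the open annulus, isotopic to the identity and without horseshoe. Fix a lift.
\begin{enumerate}
\item If $H$ is non-wandering, the rotation number $\rho$ exists and is continuous on the set of points whose forward orbit does not tend to an end \cite[Theorem~A]{LCT22}.
\item Suppose that there are orbit segments from any neighbourhood of either end to any neighbourhood of the other. Then all fixed points have the same rotation number \cite[Proposition~D]{LCT22}.
\item If $H$ is non-wandering and has no fixed point, the rotation numbers of its recurrent points lie in a single interval $(j,j+1)$, $j\in\Z$ \cite[Proposition~F]{LCT22}, \cite{Fra}.
\end{enumerate}
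\end{theorem}

\begin{theorem}[{\cite[Theorem~M]{LCT18}}]\label{ThSphere}
Let $H$ be a non-wandering homeomorphism of the sphere with zero entropy. The maximal invariant open annuli without fixed point are pairwise disjoint. They contain all the recurrent points that are not fixed.
\end{theorem}

We call these sets the \emph{$H$-annuli}. Each complementary component of an $H$-annulus is invariant and contains a fixed point.

Finally, any isotopy from the identity to a homeomorphism $F$ is homotopic to a maximal isotopy $I$ \cite{BCLR}. The latter has a transverse foliation $\F$ on the complement $\operatorname{dom}(I)$ of its fixed points \cite{LC05}. We use the vocabulary of \cite{LCT18}. A compact piece of the transverse trajectory of $z$ is equivalent to a piece of the trajectory of every point near $z$, over a slightly longer time interval \cite[Lemma~2.10]{GT1}. If a transverse trajectory has an $\F$-transverse self-intersection, then $F$ has a horseshoe \cite[Theorem~N]{LCT22}.

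\section{Bounded deviations for multitwists}\label{SecTwist}

We prove Theorem~\ref{ThTwist}. Let $\Pi$ be the group of all lifts of all powers of $F$. A lift $\gamma$ of $F^j$ has \emph{degree} $j$, and it satisfies $v_n(\gamma z)=\gamma v_{n+j}(z)$. A \emph{track} is an oriented geodesic $[v_s(z),v_t(z)]$ of $\T$ with $s\le t$. The group $\Pi$ permutes the tracks, and the length of a track is at most a constant times $t-s$.

For a vertex $v$, let $F_v$ be the lift of $F$ fixing all the edges at $v$. It has a fixed point, because the index of its Nielsen class is the Euler characteristic of the corresponding subsurface. Suppose that an edge $m$ joins $v$ to $v'$, and let $T$ generate the deck transformations fixing $m$. Then $F_{v'}=T^\nu F_v$ with $\nu\ne0$. So the stabiliser of $m$ is $\langle T,F_v\rangle\simeq\Z^2$, and only the identity fixes a path of three edges.

\begin{lemma}\label{LemOneWay}
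There are $N_0$ and a $\Pi$-invariant orientation of the edges such that a track crosses an edge negatively only within distance $N_0$ of its endpoints.
\end{lemma}

\begin{proof}
Otherwise some edge $m$ is crossed in each direction by tracks extending arbitrarily far on both sides. The map $F_v$ preserves the sides of $m$ and the distance to $m$ in $\T$. So the map it induces on the annulus $\wt M/T$ has orbit segments from any neighbourhood of either end to any neighbourhood of the other. The fixed points of $F_v$ and $F_{v'}$ give fixed points with different rotation numbers. This contradicts Theorem~\ref{ThAnnulus}(2).
\end{proof}

Suppose now that tracks are unbounded, and fix $K>2N_0+3$. Some track $[v_0(z),v_t(z)]$ contains edges $e,m,m',e'$, in this order, with the following properties. They are at distance at least $K$ from each other and from the endpoints. The edge $m'$ is in the $\Pi$-orbit of $m$. The track is positive from $e$ to $K$ edges beyond $e'$. By Lemma~\ref{LemOneWay}, $v_\ell(z)$ stays beyond $e'$ for all $\ell\geq t$.

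For an edge $a$, let $L_a^n$ (resp.\ $R_a^n$) be the set of points whose $n$-th iterate lies in the open half-plane before (resp.\ beyond) the geodesic $\wt F^n\cdot a$. These sets are open and connected. The arc that each of them bounds at infinity does not depend on $n$. We have $L_e^0\cap R_{e'}^\ell\ne\emptyset$ for all large $\ell$.

The elements of degree $-\ell$ sending $m$ to $m'$ form a coset of the deck group fixing $m'$. That group translates along $m'$ the edges adjacent to it, on both sides. Increasing $\ell$ by one shifts one side by $\pm\nu$ relative to the other. So for $\ell$ large we can choose two distinct such elements $\gamma_1,\gamma_2$ with the following property. The path $\gamma_i[e,e']$ meets $[e,e']$ exactly along $m'$, and the two paths enter and leave $m'$ in opposite orders.

\begin{claim}
For every word $w$ of length $r$ in $\gamma_1,\gamma_2$, we have $L_e^0\cap R_{we'}^{(r+1)\ell}\neq\emptyset$.
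\end{claim}

\begin{proof}
The argument follows the fundamental proposition of \cite{LCT18}; see also \cite{LC22}. By induction on $r$, the path $[e,we']$ is positive and ends with $w[m,e']$. Assume the claim for $w$, and put $t=(r+1)\ell$ and $w'=w\gamma_i$. The open sets
\[L_e^0\cup R_{we'}^{t}\qquad\text{and}\qquad L_{w'e}^{t}\cup R_{w'e'}^{t+\ell}=w'\big(L_e^0\cup R_{e'}^\ell\big)\]
are connected. Their arcs at infinity are linked, so they intersect.

A point of $L_e^0\cap L_{w'e}^t$ would give a track running backwards along $w'[e,m]$. A point of $R_{we'}^t\cap R_{w'e'}^{t+\ell}$ would give a track running backwards along $w[m',e']$. Both contradict Lemma~\ref{LemOneWay}. The sets $R_{we'}^t$ and $L_{w'e}^t$ are disjoint. Hence $L_e^0$ meets $R_{w'e'}^{t+\ell}$.
\end{proof}

We have found $2^r$ paths $[e,we']$, each contained in a track of duration $(r+1)\ell$. They share their first $K$ edges, so no two are in the same $\Pi$-orbit. This remains true after removing their extreme edges.

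On the other hand, two orbit segments that stay close on $M$ have the same track, up to $\Pi$ and up to the extreme edges. A track of duration $(r+1)\ell$ has $O(r^2)$ subpaths. As the entropy is zero, the number of $\Pi$-orbits of such subpaths is subexponential in $r$. This contradiction proves Theorem~\ref{ThTwist}.\qed

\section{Tame periodic orbits}\label{SecTame}

Suppose that $\chi(W)<0$ and that $g$ is isotopic to a periodic map $\sigma$ acting freely. The mapping torus of $g$ is a circle bundle over $W/\sigma$, so a periodic orbit $O$ projects to a loop of $W/\sigma$. We denote its homology class by $[O]$, and call $O$ \emph{essential} if the loop is not contractible. This amounts to saying that $O$ is non-contractible for a power of $g$ isotopic to the identity. Theorem~\ref{ThTame} is the case $\sigma=\mathrm{Id}$ of the next statement.

\begin{prop}\label{PropTame}
\begin{enumerate}
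\item Let $g$ be a homeomorphism of the open annulus or the torus, isotopic to the identity or to a power of a Dehn twist. If $g$ has a periodic orbit, it has a tame one.
\item Let $W,g,\sigma$ be as above. Suppose that essential orbits exist, and that no nonempty sum of their classes vanishes in $H_1(W/\sigma,\R)$. Then some essential orbit is tame.
\end{enumerate}
\end{prop}

\begin{lemma}\label{LemNorm}
Let $P$ be a compact surface with $\chi(P)\le0$. Let $\Phi$ be a homeomorphism of $P$, pseudo-Anosov relative to a periodic orbit $O$, with mapping torus $N$. Let $\xi\in H^1(N,\Z)$ be nonzero, with $\xi(O)=0$. If $\chi(P)<0$, suppose that $N$ is a circle bundle and that $\xi$ vanishes on its fibres. Then $\xi$ is negative on some interior periodic orbit.
\end{lemma}

\begin{proof}
Let $\tau$ be the class of the fibration of $N$ with fibre $P$. For $n$ large, $\xi+n\tau$ is the class of a fibration positively transverse to $O$. Its fibre has Euler characteristic $n\chi(P)$. This is clear if $\chi(P)=0$. Otherwise it holds because the fibre meets the circles of the bundle $n$ times as often as $P$ does. Since $\xi(O)=0$, it also meets $O$ exactly $n$ times as often as $P$ does. So in $N^\circ=N\setminus O$ we have $\|\xi+n\tau\|=n\|\tau\|$.

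If $\xi$ were nonnegative on all periodic orbits, Theorem~\ref{ThFried} would give $\|\xi+n\tau\|=\|\xi\|+n\|\tau\|$. Then $\|\xi\|=0$, which is impossible. So $\xi$ is negative on some periodic orbit. Using a Markov partition, follow this orbit many times and then make one excursion. This gives an interior orbit on which $\xi$ is negative.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropTame}]
Call \emph{admissible} any periodic orbit in case (1), and any essential one in case (2). Let $O$ be admissible and not tame.

Take a pseudo-Anosov component of $g$ relative to $O$. Add to it its punctures in $O$ and those complementary components that are discs. Something is added, because $g$ has no pseudo-Anosov component once $O$ is forgotten. So $O$ lies in the orbit of the resulting subsurface. These orbits of subsurfaces are therefore nested, and we choose an outermost one, represented by $P$. It is a disc or it is $\pi_1$-injective.

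Collapse the added discs to points. The return map becomes a map $\Phi$ of $P$, pseudo-Anosov relative to a single orbit $O_1$. By Theorem~\ref{ThPersist}, each interior orbit $O'$ of $\Phi$ gives an orbit of $g$. The pseudo-Anosov components of this orbit are the iterates of those of $\Phi$ relative to $O'$.

\emph{If $P$ is a disc}, then $\Phi$ has an interior fixed point. Indeed the Lefschetz number is $1$, the boundary contributes a nonpositive index, and the points of $O_1$ are not fixed. The corresponding orbit of $g$ is tame. It is admissible because $O$ is a cable of it.

\emph{If $P$ is an annulus}, then $\Phi$ preserves each boundary circle (in case (2), because $\sigma$ acts freely). By Lemma~\ref{LemNorm}, there are orbits rotating faster and slower than $O_1$. So the rotation set of $\Phi$ is a nontrivial interval. By Theorem~\ref{ThBoyland}, $\Phi$ has monotone orbits with infinitely many rotation numbers. All but finitely many of these numbers give interior orbits and admissible orbits of $g$. The latter are tame.

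\emph{Otherwise}, $P$ is a torus or $\chi(P)<0$. Let $N$ be the mapping torus of $\Phi$. If $P$ is a torus, put $E=H_1(N,\R)$. If $\chi(P)<0$, then $N$ is a circle bundle over a quotient $P'$ of $P$, and we put $E=H_1(P',\R)$. In both cases $\dim E\ge2$. Let $\mathcal K\subset E$ be the cone spanned by the periodic orbits of $\Phi$. It is spanned by finitely many of them.

Boundary orbits can be replaced by interior ones. Indeed, if a boundary orbit has a nonzero class, then a power of $\Phi$ isotopic to the identity has a nonzero rotation number on that boundary circle. In the compactified annular cover associated with this circle, the other boundary has rotation number $0$. Essential loops meet their images, since $\Phi$ preserves a measure of full support. The Poincar\'e--Birkhoff theorem then gives interior orbits whose classes lie on the same ray.

The cone $\mathcal K$ is nonzero and contains no line. For a torus, this is because periods are positive. Otherwise it follows from the hypothesis in (2), as the generators of $\mathcal K$ are now realised by essential orbits of $g$. So there are a nonzero integral class $\xi$, nonnegative on $\mathcal K$, and a nonzero generator $O'$ with $\xi(O')=0$. By Lemma~\ref{LemNorm}, $O'\neq O_1$, so $O'$ is interior.

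The orbit $O'$ gives an admissible orbit of $g$. If it is not tame, its outermost subsurface is strictly smaller than $P$. Otherwise Lemma~\ref{LemNorm} would apply to the corresponding pseudo-Anosov map, and Theorem~\ref{ThPersist} would give an orbit of $\Phi$ with $\xi<0$. Chains of subsurfaces are finite, so repeating the argument ends with a tame admissible orbit.
\end{proof}

\section{Closing orbits in pieces with genus}\label{SecGenus}

From now on $f$ is as in Theorem~\ref{ThMain}. In this section, $B$ is an open disc without periodic points, and $V(D)$ has the same genus $h\geq1$ for all discs $D\subset B$. We denote $V=V(B)$, its fill by $W$ and its return map by $G$. Note that $V$ contains no periodic point.

\begin{prop}\label{PropGenus}
After adding to $X_0$ the orbits of finitely many periodic points of $W$, the following holds. There is a homeomorphism $\varphi$, supported in a disc contained in $B$, such that $\varphi\circ G$ has a periodic orbit that meets $B$ and is tame in $W$.
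\end{prop}

\subsection{Transitivity}

For a disc $D\subset V$ and a power $F$ of $G$, let $V_F(D)$ be the component of $\bigcup_nF^n(D)$ containing $D$.

\begin{lemma}\label{LemTrans}
Every $V_F(D)$ has genus $h$. There is $x\in B$ whose forward and backward orbits under every power of $G$ are dense in $V$.
\end{lemma}

\begin{proof}
Shrinking $D$ and replacing it by an iterate, we may suppose $D\subset B$. The frontier of $\bigcup_nF^n(D)$ has finitely many $G$-iterates. Their union is closed, invariant and nowhere dense. If a disc $D'\subset D$ avoids this union, then $V(D')\subset V_F(D)$, which gives the genus. Two subsurfaces of $V$ of genus $h$ must intersect. So every power of $G$ is transitive on $V$, and $x$ is given by Baire's theorem.
\end{proof}

In particular, the loops of $V_F(D)$ span $H_1(\ol W,\R)$. Such a loop is covered by a chain of iterates of $D$. Consider a universal cover on which $F$ lifts, a lift $\wt D$ of $D$, and the group $\Pi$ of lifts of powers of $F$. Lifting the chain shows that
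\begin{equation}\label{EqChain}
\text{the image of }\pi_1(V_F(D))\text{ lies in }\big\langle\gamma\in\Pi\mid\gamma\wt D\cap\wt D\ne\emptyset\big\rangle.
\end{equation}

In the next lemma, $\ol W$ may be seen as a surface, or as an orbifold with cone points of order $3$ at the ends of $W$.

\begin{lemma}\label{LemUnbounded}
Consider a finite family of disjoint simple closed curves, each preserved by $F$ up to isotopy, one of which is essential in the surface $\ol W$. Define $v_n$ by \eqref{EqItin} on the tree dual to their lifts. Then $(v_n(\wt x))$ is unbounded for $n\ge0$ and for $n\le0$.
\end{lemma}

\begin{proof}
We may suppose that the curves avoid the orbit of $x$. If one half of the sequence is bounded, the whole set $Z(\wt x)=\{v_n(\wt x)\}$ is bounded, by density of each half-orbit. Let $v_s(\wt x),v_t(\wt x)$ realise its diameter. Choose a disc $D\ni x$ so small that $v_s$ and $v_t$ are constant on $\wt D$.

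For $z\in\wt D\cap\Pi\wt x$, the set $Z(z)$ is a translate of $Z(\wt x)$ and contains these two vertices. So its centre is their midpoint. We have $Z(\gamma z)=\gamma Z(z)$, and $\Pi\wt x$ is dense in $\wt D$. Hence every $\gamma$ with $\gamma\wt D\cap\wt D\neq\emptyset$ fixes this midpoint. By \eqref{EqChain}, the loops of $V_F(D)$ are homotopic into one complementary component of the curves. They cannot span $H_1(\ol W,\R)$, a contradiction.
\end{proof}

\subsection{Absence of twisting}

\begin{prop}\label{PropNoTwist}
Suppose $\chi(W)<0$. Then a power of $G$ is isotopic to the identity on $W$, and all its periodic orbits in $W$ are contractible in $W$.
\end{prop}

\begin{proof}
Since the entropy is zero, a power $F$ of $G$ is isotopic on $W$ to a multitwist. We take its curves non-peripheral and pairwise non-isotopic, with nonzero exponents. Suppose that there is at least one curve.

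The orbifold $\ol W$ is hyperbolic, and the curves are isotopic to distinct geodesics in it. It has a finite characteristic cover which is a closed surface. After replacing $F$ by a power, Theorem~\ref{ThTwist} applies to a lift of $F$ to this cover. So $(v_n(\wt x))$ is bounded. By Lemma~\ref{LemUnbounded}, every twisting curve bounds a disc in $\ol W$.

Hence $F$ is isotopic to the identity on $\ol W$, and it has a lift $\wt F$ to the universal cover of this surface fixing all the lifts of the ends. Apply Lemma~\ref{LemUnbounded} to any essential curve. It shows that both half-orbits of $\wt x$ are unbounded.

Let $c$ be an outermost twisting curve. It surrounds two ends $y,y'$ that are not both surrounded by a smaller twisting curve. Take lifts $\wt y,\wt y'$ inside the same lift of $c$, and consider the annulus obtained by removing $\wt y$ from the plane. In it, the fixed point $\wt y'$ and any other lift of $y$ have rotation numbers that differ by the exponent of $c$. The orbit of $x$ comes arbitrarily close to $y$, and its lifts are unbounded both before and after. This contradicts Theorem~\ref{ThAnnulus}(2). So $F$ is isotopic to the identity on $W$.

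Now let $y\in W$ be periodic. It lies in a hole. Adding its orbit to $X_0$ replaces $W$ by a surface $W'$, obtained by removing the holes that meet this orbit. By the first part, a power of $G$ is isotopic to the identity on $W'$. On $W$, this power is then isotopic, relative to $y$, to a map supported in disjoint discs and collars, with $y$ in one of the discs. So $y$ is contractible.
\end{proof}

\subsection{Orbits run in one direction}

Let $F$ be a power of $G$ with an isotopy from the identity on $\ol W$. A \emph{return} of a disc $D$ is a loop formed by the trajectory from a point $z\in D$ to $F^n(z)\in D$, $n\ge1$, closed by an arc of $D$.

\begin{prop}\label{PropOneWay}
There is a disc $D_0\ni x$ such that no nonempty sum of returns of $D_0$ vanishes in $H_1(\ol W,\R)$.
\end{prop}

\begin{proof}
We may take the isotopy maximal, with transverse foliation $\F$. We work in the universal cover of the component of its domain containing $V$. Let $\beta$ be the transverse trajectory of a lift $\wh x$ of $x$, and $\phi$ the leaf of $\wh x$.

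Given $n$, let $D\ni x$ be small enough. Then the trajectories through $\wh D$ follow $\beta|_{[-n,n]}$, and returns to $D$ take a long time. So each return is represented by a transverse loop, closed up on the projection of $\phi$. Around a closing point, a lift of this loop is equivalent to a translate of $\beta|_{[-n,n]}$. Between two closing points it is equivalent to a piece of a translate of $\beta$, because the orbit of $x$ is dense.

Suppose that the proposition is false. Then for every $n$ there is a null-homologous sum of such loops. Its dual function is bounded, and changes in the same direction each time a leaf crosses one of the loops. Hence each leaf meets a bounded number of translates of $\beta|_{[-n,n]}$, with a bound depending on $n$.

Since $x$ is recurrent, $\beta$ crosses $\phi$ and later $T\phi$, for some deck transformation $T$. Closing this piece gives a transverse loop $\Gamma$. The \emph{band} of a lift of $\Gamma$ is the set of leaves it meets. By the above, each leaf lies in a bounded number of bands.

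\begin{claim}
The path $\beta$ leaves every band it meets, in both time directions.
\end{claim}

Suppose that the set $\mathcal E$ of lifts of $\Gamma$ whose band contains $\beta(t)$ for all large $t$ is nonempty. It is finite. For this argument we replace $x$ by a late iterate, so that these bands contain $\beta|_{[0,+\infty)}$. Choose $n$ such that $\beta|_{[0,n]}$ leaves all the other bands containing $\phi$, and a small disc $D$ as above.

If the forward orbit of $\wh x$ visits $R\wh D$, then the bands of $R^{-1}\mathcal E$ contain $\beta|_{[0,n]}$. So $R$ preserves $\mathcal E$. By density of the orbit, the same holds for every deck transformation $R$ such that an iterate of $\wh D$ meets $R\wh D$. The stabiliser of $\mathcal E$ is virtually cyclic. By \eqref{EqChain}, the loops of $V_F(D)$ then span at most a line in homology, a contradiction. Negative times are treated in the same way, and the claim is proved.

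The path $\beta$ has no $\F$-transverse intersection with its translates, as $F$ has no horseshoe. It runs through more than one period of the band $\mathcal B$ containing $\phi$ and $T\phi$. If it entered and left $\mathcal B$ on the same side, it would intersect $T\beta$ transversally. So it crosses $\mathcal B$, say from left to right. A translate of $\beta$ crossing $\mathcal B$ from right to left would intersect some $T^j\beta$ transversally. (These two facts are \cite[Propositions~2.15 and~2.16]{GT1}; they are used in the same way in \cite[Section~5]{GT2}.) So every crossing of a band by $\beta$ is from left to right.

Choose $n$ such that $\beta|_{[-n,n]}$ enters and leaves all the bands containing $\phi$, and a small disc $D$ as above. Every passage of a lifted return through a band is then a translate of a passage of $\beta$. The passage through $\mathcal B$ is one of them. So, with the right sign convention, every return has intersection number at least $1$ with $\Gamma$. No sum of returns of $D$ can vanish, a contradiction.
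\end{proof}

\subsection{Proof of Proposition~\ref{PropGenus}}

If $W$ is a torus, then $W=S$ and $f$ has no periodic point. By the Lefschetz formula, $f$ is isotopic to the identity or to a power of a Dehn twist. Close an orbit in $B$ and apply Proposition~\ref{PropTame}(1). Every periodic orbit of the perturbation meets $B$, so we are done.

Otherwise, by Proposition~\ref{PropNoTwist}, $G$ is isotopic on $W$ to a periodic map $\sigma$. We first make its action free. The number of points of $\ol W$ with nontrivial stabiliser is bounded in terms of $h$. Enlarge $X_0$ so that the number of ends among them is maximal.

Suppose that $\sigma^j\neq\mathrm{Id}$ fixes a point of $W$. It lifts to an elliptic isometry of the universal cover of the orbifold $\ol W$. The corresponding lift of $G^j$ agrees with this isometry at infinity and above the ends. By Brouwer's theorem it has a fixed point, which therefore lies above $W$. Adding its orbit to $X_0$ creates one more end with nontrivial stabiliser, a contradiction. So $\sigma$ acts freely.

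Let $m$ be the order of $\sigma$, let $F=G^m$, and let $D_0$ be given by Proposition~\ref{PropOneWay}. By Lemma~\ref{LemTrans}, there is a disc $D\subset B$ around $x$ with the following property. For each residue $j$ modulo $m$, there is $k_j\equiv j$, positive and smaller than the first return time of $D$, with $G^{k_j}(D)\subset D_0$. Close an orbit in $D$, and call $g=\varphi\circ G$ the result.

The periodic orbits of $g$ avoiding $D$ are orbits of $G$. They are not essential, by Proposition~\ref{PropNoTwist}. Suppose that a nonempty family of orbits meeting $D$ has classes adding up to zero in $H_1(W/\sigma,\R)$. Split them into orbits of $g^m$. The sum of the classes of these in $H_1(W,\R)$ is $\sigma$-invariant and projects to zero, so it is zero.

Each of these orbits of $g^m$ is made of orbit segments of $G$ and of jumps in $D$. Postpone each jump by the suitable $k_j$, so that it takes place in $D_0$ at a time divisible by $m$. This does not change the homotopy class, and it turns the orbit into a sum of returns of $D_0$ for $F$. This contradicts Proposition~\ref{PropOneWay}.

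So the essential orbits of $g$ are exactly those meeting $D$, and Proposition~\ref{PropTame}(2) concludes the proof.\qed

\section{Closing orbits in planar pieces}\label{SecPlanar}

In this section, $B$ is an open disc without periodic points and $V=V(B)$ is planar. We keep the notations $W$ and $G$. Now $\ol W$ is a sphere.

\begin{prop}\label{PropPlanar}
There are an open annulus $A\subset W$, whose distinct iterates are disjoint, and a homeomorphism $\varphi$ supported in a disc of $A\cap B$, with the following properties. If $H$ is the return map of $A$, then $\varphi\circ H$ has a periodic orbit that meets $B$ and is tame in $A$. The annulus $A$ separates two periodic points of $\ol W$ whose orbits avoid $A$.
\end{prop}

Let $H$ be a power of $G$ and $y_0,y_1\in\ol W$ two of its fixed points. We denote by $\rho$ the rotation number for a lift of $H$ to the universal cover of $\ol W\setminus\{y_0,y_1\}$. If an open disc of this annulus has period $k$, all its recurrent points have the same rotation number, which lies in $\frac1k\Z$.

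\begin{lemma}\label{LemFill}
Let $C\subset\ol W\setminus\{y_0,y_1\}$ be an essential, invariant, connected open set. Suppose that its recurrent points have rotation numbers in a closed interval $J$. Then the fill of $C$ in this annulus is an invariant annulus, whose periodic points have rotation numbers in $J$.
\end{lemma}

\begin{proof}
A periodic point of the fill lies in $C$ or in a periodic hole. Such a hole has compact lifts, so $\rho$ is constant on it, and it meets $\ol C$. In both cases we conclude by Theorem~\ref{ThAnnulus}(1).
\end{proof}

\begin{lemma}\label{LemTwist}
One of the following holds.
\begin{enumerate}
\item All the recurrent points of $B$ lie in the same $H$-annulus and have the same rotation number in it.
\item There is an $H$-invariant annulus $A\subset W$ without fixed point, and $\varphi$ supported in a disc of $A\cap B$, such that $\varphi\circ H$ has a monotone periodic orbit in $A$ that meets $B$.
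\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (1) fails for two recurrent points $x_0,x_1\in B$. If they lie in the same $H$-annulus, choose fixed points $y_0,y_1$ on its two sides. Then $\rho(x_0)\neq\rho(x_1)$. If they lie in different $H$-annuli, maximality gives a fixed point $y$ between these. We then choose $y_i$ on the far side of the annulus of $x_i$. By Theorem~\ref{ThAnnulus}(3), $\rho(x_i)$ is not an integer.

Let $n$ be a large prime, so that $n\rho(x_i)\notin\Z$. The $H^n$-annulus $V_i$ containing $x_i$ must separate $y_0$ from $y_1$. The map $H$ permutes the $H^n$-annuli that do so and preserves their order, so $V_i$ is $H$-invariant. Its recurrent points have rotation numbers in a closed interval $J_i$ of length $1/n$.

In the first case, $J_0\cap J_1=\emptyset$. In the second case, the $J_i$ contain no integer. Moreover $V_i$ separates $y_i$ from $y$, by the same argument applied to this pair of fixed points. So $y$ lies between $V_0$ and $V_1$.

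In both cases $V_0\neq V_1$. Let $Z$ be the compact region between them. It is connected and invariant, and $\rho$ is continuous on it. On the frontier of $Z$, $\rho$ takes its values in $J_0\cup J_1$ and meets both intervals. Somewhere on $Z$ it takes a value outside $J_0\cup J_1$. So $\rho(Z)$ contains a nontrivial interval $[a,b]$ disjoint from $J_0\cup J_1$. We choose $a,b$ irrational, and such that $[a,b]$ contains no integer and no rotation number of an end of $W$.

Let $C$ be a component of $\{z\in Z\mid a<\rho(z)<b\}$. It is open in the sphere, and $\rho$ equals $a$ or $b$ on its frontier. Hence $J=\ol{\rho(C)}$ is a nontrivial interval with an irrational endpoint. As $\rho$ is not constant on $C$, this set is essential. It is therefore invariant, by the order argument used above. Let $A$ be its fill. By Lemma~\ref{LemFill}, $A$ contains no fixed point and no end of $W$.

The annulus $A$ separates $x_0$ from $x_1$. So $A\cap B$ contains a line $\lambda$ joining the two ends of $A$. Let $p/q$ be a fraction with smallest denominator in the interior of $J$. Denote by $T$ the generator of the deck group of $\wt A$. Then $\wt H^qT^{-p}(\wt\lambda)$ meets $\wt\lambda$. Otherwise one side of $\wt\lambda$ would be forward invariant, and all recurrent points of $A$ would have rotation numbers on the same side of $p/q$.

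Closing near $\lambda$ gives $\varphi$, and an orbit $O$ of $\varphi\circ H$ with period $q$ and rotation number $p/q$. If $O$ is monotone, we are done. If not, apply Theorem~\ref{ThBoyland} to its pseudo-Anosov representative. The Farey interval of $p/q$ contains $J$ strictly, by the choice of $p/q$ and because $J$ has an irrational endpoint. So this representative has an interior monotone orbit with rotation number outside $J$. By Theorem~\ref{ThPersist}, so does $\varphi\circ H$. That orbit is not an orbit of $H$, by Lemma~\ref{LemFill}, so it meets $B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropPlanar}]
Apply Lemma~\ref{LemTwist} to $H=G$. In case (2) we are done, since each side of $A$ contains a fixed point. In case (1), take fixed points $y_0,y_1$ on the two sides of the $G$-annulus. All recurrent points of $V$ have the same rotation number $r\notin\Z$.

If $r$ is irrational, then $V$ is essential. By Lemma~\ref{LemFill}, its fill $A$ in the annulus has no periodic point. Close an orbit in $B$ and apply Proposition~\ref{PropTame}(1) in $A$. The tame orbit obtained must meet $B$.

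Suppose that $r=p/q$ is irreducible, with $q\ge2$. By Theorem~\ref{ThAnnulus}(3), a $G^q$-annulus meeting $B$ does not separate $y_0$ from $y_1$. Together with its side not containing these points, it forms a disc. The map $G$ permutes the $G^q$-annuli. If $G^j$ preserves this annulus, it preserves the disc, so $jr\in\Z$. Hence such an annulus has period exactly $q$ under $G$.

Apply Lemma~\ref{LemTwist} to $H=G^q$. In case (1), all the return times of $B$ under $G$ would be multiples of $q$. This is impossible, as $V=\bigcup_nG^n(B)$ is connected. So we are in case (2). The annulus $A$ lies in a $G^q$-annulus, so its return map is $G^q$, as required.
\end{proof}

\section{From tame sets to integrable maps}\label{SecModel}

\begin{prop}\label{PropModel}
There is a universal constant $C$ with the following property. Let $g$ be a homeomorphism of $S$, and $X$ a tame finite invariant set which is the vertex set of a triangulation $\tau$. Suppose that all the triangles of $\tau$ and of $g(\tau)$ have diameter at most $\delta$. Then some integrable diffeomorphism is at distance at most $C\delta$ from $g$.
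\end{prop}

Fix a lift $\wt g$ to the universal cover of $S\setminus X$. Two points of this cover are \emph{close} if they are joined by a path whose projection has diameter at most a universal multiple of $\delta$. Points of the same triangle are close, and so are their images under $\wt g$. A partially defined map $\Psi$ is \emph{good} if it has a lift such that $\wt\Psi(z)$ is close to $\wt g(z)$ for all $z$.

A path is \emph{tight} if it crosses each lifted edge at most once. Any path with the same endpoints meets all the triangles that a tight path meets. Therefore
\begin{equation}\label{EqTight}
\text{all the points of a tight path with close endpoints are close.}
\end{equation}

\subsection{The periodic part}

Put the canonical reducing curves of $g$ in minimal position with $\tau$, so that their lifts are tight. Thicken them into annuli that $\tau$ meets along vertical segments, and let $P$ be the complement of these annuli. The class induced by $g$ on $P\setminus X$ is periodic, and $g$ twists nontrivially around each annulus. Represent the periodic class by an isometry $\sigma$ of a hyperbolic metric with cusps and geodesic boundary.

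The \emph{ends} of a lifted component of $P\setminus X$ are its cusps and the half-planes beyond its boundary lines. We lift $\sigma$ so that it acts on ends as $\wt g$ does.

The edges of $\tau$ cut $P$ along essential arcs. Each isotopy class of these arcs contains a geodesic orthogonal to the boundary, which we call a \emph{core}. The cores cut $P$ into \emph{cells}. Each cell corresponds to a lifted triangle whose vertices lie in three different ends.

Thicken the cores and all their $\sigma$-iterates into a $\sigma$-invariant family of strips, foliated by \emph{ties} parallel to them. Near a cusp, a strip is a thin wedge. We take the strips so thin that two lifted strips meet only if their central geodesics cross or coincide. After conjugating $\sigma$, we can suppose that the arcs of $\tau\cap P$ are ties in the interior of the strips of their cores.

\begin{lemma}\label{LemGood}
The map $\sigma$ is good outside the strips of the compact cores $a$ such that $\sigma(a)$ is also a core.
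\end{lemma}

\begin{proof}
To a point of the cover, attach the core whose strip contains it if there is one, and otherwise the three sides of its cell. Each attached core is parallel to an edge of the triangle containing the point.

Suppose that a core attached to $\wt\sigma(z)$ crosses the image of a core attached to $z$. Their four ends are linked. So the $\wt g$-image of an edge next to $z$ meets an edge next to $\wt\sigma(z)$, and $\sigma$ is good at $z$.

Otherwise, as the strips are thin, $\wt\sigma$ sends the cell or the core of $z$ to that of $\wt\sigma(z)$. In the case of cells, the $\wt g$-image of the first triangle and the second triangle have their vertices in the same three ends, so they intersect. In the case of a core ending in a cusp, all the edges involved share a vertex.
\end{proof}

The excluded strips are a real obstacle. They can be long, and $g$ can slide along them as it does along a saddle connection. We will replace this sliding by a Hamiltonian flow.

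\subsection{A time coordinate on the boundary}

Let $\wt c$ be a lift of a reducing curve, and $\wt c'$ the lift with the same endpoints as $\wt g(\wt c)$. Let $(e_n)$ be the successive edges crossing $\wt c$. The arcs $\wt g(e_n)$ are disjoint and separate the endpoints of $\wt c'$. So their first intersection points with $\wt c'$ occur in increasing order, and consecutive ones are close. Send $e_n\cap\wt c$ to these points and interpolate. By \eqref{EqTight}, this gives a good homeomorphism from each reducing curve to the next. We transport it vertically to the boundary circles of $P$.

Fix a $\sigma$-orbit of boundary circles, and in it a $\sigma$-orbit $E$ of points outside all strips. By Lemma~\ref{LemGood}, $\sigma$ is good on $E$. On each interval between consecutive points of $E$, truncate the previous homeomorphism to the image of this interval under $\sigma$. Then perturb the result into a piecewise linear homeomorphism $F_0$ equal to $\sigma$ on $E$. By \eqref{EqTight}, $F_0$ is good.

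Starting from the opposite sides of the annuli, we get in the same way a good map $F_1$. The lifted return maps of $F_0$ and $F_1$ have different rotation numbers, because the twist is nontrivial. All convex combinations of $F_0$ and $F_1$ are good, by \eqref{EqTight}. One of them, say $F$, has a return map with irrational rotation number. By Denjoy's theorem, this return map is conjugate to a rotation.

So each lifted boundary line $c$ has a coordinate $t_c$, increasing for the boundary orientation and defined up to a constant, in which $F$ acts by translations. Let $N$ be the order of $\sigma$. We scale the coordinates so that $\wt F^N$ differs from $\wt\sigma^N$ by the translation of length $Ns_c$, with $s_c=\pm1$. The sign $s_c$ depends only on the $\sigma$-orbit of $c$.

\subsection{Sliding along the strips}

Let $a$ be a compact core joining $c$ to $c'$. Evaluating $u=t_c-t_{c'}$ at the endpoints of a tie gives a monotone coordinate on the set of ties of its strip. It is defined up to a constant and a sign. If $\sigma(a)$ is also a core, $F$ induces an isometry between the two $u$-lines.

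Consider a maximal chain $a,\sigma(a),\dots$ of cores. We choose the constants along it as follows.
\begin{itemize}
\item If the chain does not close up, we make all these isometries read $u\mapsto u$.
\item If it closes up with its two sides exchanged, the return isometry is a reflection. We put the origin at its centre, so that the isometries read $u\mapsto\pm u$.
\item If it closes up after $m$ steps without exchange, the return isometry is the translation by $m(s_c-s_{c'})$. We make each step read $u\mapsto u+\beta$, with $\beta=s_c-s_{c'}$.
\end{itemize}
We put $\beta=0$ in the first two cases.

Give the compact strips a smooth coordinate $w\in[-L,L]$, constant on ties and $\sigma$-invariant up to sign, with $L$ large. Conjugate $\sigma$ by a homeomorphism supported in the strips of the cores, so that $w=u$ between the two extreme edges of each. Lemma~\ref{LemGood} remains true. Let $\chi(w)\geq0$ be an even cut-off function equal to $1$ except near $\pm L$. Let $\Psi_0$ be the composition of $\sigma$ with the time-one map of $\chi\beta\,\partial_w$.

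\begin{lemma}
The map $\Psi_0$ is good on $P\setminus X$.
\end{lemma}

\begin{proof}
It remains to consider the strip of a compact core $a$ such that $\sigma(a)$ is a core. Take a tie between its extreme edges, with endpoints $p,p'$. Then $\wt F(p)$ and $\wt F(p')$ are close to $\wt g(p)$. Truncate their positions to the part of the strip of $\sigma(a)$ between its extreme edges. This gives two ties $k,k'$.

Go from $\wt F(p)$ along the boundary, cross the strip between $k$ and $k'$, and follow the other boundary line to $\wt F(p')$. This path can be taken tight. So all the ties between $k$ and $k'$ are close to $\wt g(p)$. By monotonicity of $t_c$ and $t_{c'}$, the image under $\Psi_0$ of our tie is one of them, after the same truncation. Hence $\Psi_0$ is good on our tie.

Each of the two remaining margins of the strip lies in a single triangle. The map $\Psi_0$ is monotone in $w$ and is good on the two ties bounding a margin. By \eqref{EqTight}, it is good on the margin.
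\end{proof}

\subsection{Proof of Proposition~\ref{PropModel}}

Fill in the punctures, and give $P$ a $\sigma$-invariant smooth structure and area form $\omega$. Choose a $\sigma$-invariant Morse function $H$, equal to $s_c$ on each boundary circle $c$. We require that its Hamiltonian vector field $X_H$ run along $c$ in the direction $s_c$ without vanishing.

In a strip where $\beta\neq0$, both sides are then traversed in the direction of $\beta\partial_w$. So we can also require that $H$ depend there only on the coordinate along the ties, with no critical point. Then $\chi\beta\partial_w=\lambda X_H$ for a smooth $\sigma$-invariant function $\lambda\ge0$.

For $\eta>0$ small, let $\Psi$ be the composition of $\sigma$ with the time-one map of $(\lambda+\eta)X_H$. It preserves $H$ and the area form $\omega/(\lambda+\eta)$. It is uniformly close to $\Psi_0$, and it is good on $\partial P$.

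Consider an annulus, with vertical coordinate $r\in[0,1]$. The flow gives angle coordinates $\theta_0,\theta_1$ on its two boundary circles, in which the good lifts of $\Psi$ are translations by some $\rho_0,\rho_1$. Extend $\theta_0,\theta_1$ vertically and put $\theta=(1-r)\theta_0+r\theta_1$. In the coordinates $(\theta,r)$ of this annulus and of its image, define
\[\Psi(\theta,r)=\big(\theta+(1-r)\rho_0+r\rho_1,\ r\big).\]
We compose with $(\theta,r)\mapsto(-\theta,1-r)$ when the sides are exchanged. By monotonicity, the vertical through the image of a point lies between the images of the two endpoints of the vertical through this point. So $\Psi$ is good on the annulus, by \eqref{EqTight}.

Near $\partial P$, the map $\Psi$ is a shear in action-angle coordinates. Use these coordinates to glue the annuli smoothly to $P$, smooth the shear by an arbitrarily small change, and extend $H$ as a Morse function of $r$. We obtain a homeomorphism within a universal multiple of $\delta$ from $g$, which is topologically conjugate to an integrable diffeomorphism. Approximating the conjugacy by a diffeomorphism finishes the proof.\qed

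\section{Proofs of Theorem~\ref{ThMain} and Corollary~\ref{CoroMain}}\label{SecEnd}

\begin{proof}[Proof of Theorem~\ref{ThMain}]
Fix $\delta>0$. Take a fine triangulation of $S$ and small disjoint open discs around its vertices, which we call \emph{test discs}. Any finite set meeting all the test discs is the vertex set of a fine triangulation: move the vertices, then subdivide.

By Proposition~\ref{PropModel}, it is enough to find $g=\varphi\circ f$, with $\varphi$ supported in the test discs, having a tame finite invariant set that meets all of them. Indeed, if the first triangulation is fine enough, $g$ is $\delta$-close to $f$ and the hypothesis on diameters holds.

For each test disc containing a periodic point, put one such orbit in $X_0$. Treat the other test discs one after the other, building discs $B_l$ with pairwise disjoint orbits $U(B_l)$. If a test disc meets none of the previous $U(B_l)$, take it as a new $B_l$. If it meets $U(B_l)$, shrink $B_l$ so that a forward iterate of $B_l$ lies in it.

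Shrink the $B_l$ again, so that they do not return before making these visits. Then any orbit through $B_l$, for a perturbation supported in $\bigcup_lB_l$, visits the corresponding test discs. Shrink them once more, so that the genus of $V(B_l)$ is minimal among the sub-discs of $B_l$.

If the fill of $V(B_l)$ is a disc, it contains a periodic point, whose orbit we add to $X_0$. Now no $V(B_l)$ lies in a disc of $S\setminus X_0$. So the fills $W_l$ and their distinct iterates are pairwise disjoint. Adding to $X_0$ periodic points of one $W_l$ does not affect the others.

If $W_l$ has genus, apply Proposition~\ref{PropGenus} and put $A_l=W_l$. If it is planar, apply Proposition~\ref{PropPlanar} and call $A_l$ the annulus obtained. In that case, add to $X_0$ the orbits of the two periodic points that $A_l$ separates, when they lie in $W_l$.

The sets $A_l$ and their distinct iterates are disjoint and $\pi_1$-injective in $S\setminus X_0$. Let $\varphi$ be the product of the perturbations, and $g=\varphi\circ f$. For each $l$, the map $g$ has a periodic orbit $O_l$ that meets $B_l$ and is tame in $A_l$. The set $X=X_0\cup\bigcup_lO_l$ meets all the test discs.

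It remains to show that $X$ is tame. In each iterate of each $A_l$, choose a compact subsurface whose complement is a union of collars of the ends. We take it large enough to contain the points of $X$ and the part of the support of $\varphi$ lying there. The map $g$ permutes these subsurfaces up to isotopy relative to $X$. So a pseudo-Anosov component of $g$ can be isotoped inside one of them, or outside all of them.

The first case contradicts the tameness of $O_l$. In the second case the component is $\pi_1$-injective in $S\setminus X_0$, and $f$ induces the same class on it as $g$. This is impossible, as $f$ has zero entropy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CoroMain}]
One implication is Theorem~\ref{ThMain}. For the other, an ergodic measure of an integrable diffeomorphism is carried by a level set of its first integral, which is a finite graph. So integrable diffeomorphisms have zero entropy. By Katok's theorem \cite{Kat}, a $C^{1+\alpha}$ diffeomorphism with positive entropy has a hyperbolic horseshoe. All $C^0$-close homeomorphisms then have positive entropy, so none of them is integrable.
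\end{proof}

\end{document}
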